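\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[KdV equation]{Soliton resolution for the Korteweg-de Vries equation
with slowly decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of the KdV solution for every smooth
initial profile in $L^p$, $p<4$. The mass may be infinite, and no assumption is
made on the spectrum of the associated Schr\"odinger operator. Outside a set of
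times of density zero, the solution splits in the uniform norm into solitons,
one for each negative eigenvalue. In particular, embedded eigenvalues leave no
coherent structure behind. The statement is false for every $p>4$, and the
exceptional times cannot be dispensed with for any $p>2$. The proof rests on a
new monotonicity formula for the KdV equation.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the behavior as $t\to\infty$ of real solutions to
the Korteweg-de Vries (KdV) equation
\begin{equation}\label{KdV}
\partial_tu-6u\partial_xu+\partial_x^3u=0,\qquad u(x,0)=q(x),\qquad x\in\mathbb R,
\end{equation}
when $q$ decays slowly. For rapidly decaying $q$ the answer comes from the
inverse scattering transform (IST) for $\LL_q=-\partial_x^2+q$. Each negative
eigenvalue of $\LL_q$ produces a soliton, and the rest of the solution disperses
\cite{ES,DVZ,GT}. This is known as \emph{soliton resolution}.

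For long-range $q$ the positive spectrum of $\LL_q$ is much more complicated.
Wigner-von Neumann profiles $Ax^{-1}\sin2\omega x$ may carry embedded
eigenvalues. Slightly slower decay allows a dense set of them \cite{Naboko}, and
outside $L^2$ there may be no absolutely continuous spectrum at all \cite{KLS}.
Matveev \cite{Mat} proposed finding the large time behavior of KdV solutions with
smooth Wigner-von Neumann data. Rybkin \cite{Ryb} showed that embedded
eigenvalues contribute explicit terms to the solution, the bounded
\emph{positons}, which move to the left. He left open Pelinovsky's question of
whether these terms disperse or persist as breathers. The contribution of a
Wigner-von Neumann resonance was later studied in \cite{Ryb25}, and an IST for
general $L^2$ data is given in \cite{L2}. Virial arguments exclude localized
breathers and give local decay of certain finite energy solutions \cite{MP}. For
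the Benjamin-Ono equation with weighted data, soliton resolution is proved in
\cite{GGM}. We know of no earlier result on soliton resolution for general
decaying KdV data of infinite mass.

We prove (Theorem \ref{main}) that soliton resolution holds for \emph{every}
smooth $q\in L^p$ with $p<4$, and so whenever $q(x)=O(|x|^{-\alpha})$ with
$\alpha>1/4$. If $-\kappa_1^2<-\kappa_2^2<\dots$ are the negative eigenvalues,
there are $x_j(t)=4\kappa_j^2t+o(t)$ such that for each $J$
\[
\sup_{x\in\mathbb R}\Big|u(x,t)+\sum_{j\le J}2\kappa_j^2\sech^2\kappa_j(x-x_j(t))\Big|
\longrightarrow2\kappa_{J+1}^2
\]
as $t\to\infty$ along a set of density one. The limit is the height of the
largest soliton not yet subtracted, and it is zero if none is left. We also show
(Theorem \ref{sharp}) that this fails for each $p>4$, and that for each $p>2$
some exceptional times must be allowed. We do not settle the endpoint $p=4$, and
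we do not describe the shape of the decaying part.

The exponent $4$ arises as follows. Up to time $T$ the solution is essentially
determined by the data within distance $T$, whose mass $M$ is at most of order
$T^{1-2/p}$. Radiation of mass $M$ can stay focused for a total time of order at
most $M^2$, and $T^{2-4/p}=o(T)$ exactly when $p<4$. To obtain the bound $M^2$ we
use an interaction Morawetz estimate in place of inverse scattering. For
defocusing generalized KdV equations, Tao \cite{Tao} discovered that energy moves
to the left faster than mass, and Dodson \cite{Dodson} turned this into a
localized interaction estimate. The KdV nonlinearity has no defocusing sign. Our
main observation is that a monotonicity formula nevertheless holds when
$\LL_q\ge0$, and that in general its defect is controlled by $\sum\kappa_j^7$.
Near the solitons we use local smoothing in the manner of Kato \cite{Kato} and
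Martel and Merle \cite{MM}.

Our conventions are as follows. A prime denotes $\partial_x$, and $C_b^\infty$ is
the space of smooth functions that are bounded together with all derivatives. The
upper density of $S\subset(0,\infty)$ is
$\limsup_{T\to\infty}|S\cap[0,T]|/T$, and a set has density one if its complement
has upper density zero. We write $A\lesssim B$ for $A\le CB$. When a time
interval $[0,T]$ is under discussion, $A\lessapprox B$ means that
$A\le C_\eps T^\eps B$ for every $\eps>0$. Constants may depend on $q$ but never
on $T$.

Section \ref{tools} sets up the problem and provides a priori bounds. Section
\ref{mono} contains the monotonicity formula. The main theorem is stated and
proved in Section \ref{resol}, and Section \ref{examples} shows that it is sharp.

\section{Setting and basic tools}\label{tools}

Our standing assumption is

\begin{hypothesis}\label{hyp}
$q$ is real and $q\in C_b^\infty\cap L^p$ for some $2\le p<4$.
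\end{hypothesis}

Since $q$ is bounded, this includes all $p<2$ as well. We put $\nu=2/p-1/2>0$.

\subsection{The flow and the Lax pair}
We use the following result of Wang \cite[Theorems 1.1 and 1.2]{Wang}. For every
real $q\in C_b^\infty$, problem \eqref{KdV} has a unique solution in
$C^\infty(\mathbb R;C_b^\infty)$, and
\begin{equation}\label{poly}
\|\partial_x^ju(\cdot,t)\|_\infty\le C_j(1+|t|)^{j+3},\qquad j\ge0.
\end{equation}
Moreover, on bounded subsets of $C_b^\infty$ the map $q\mapsto u$ is continuous
from $C^\infty_{\rm loc}$ to $C([-T,T];C^\infty_{\rm loc})$. We refer to the last
property as \emph{locality}. Applied to translates of $q$, it shows that under
Hypothesis \ref{hyp} $u(x,t)\to0$ as $|x|\to\infty$.

Let $-\kappa_1^2<-\kappa_2^2<\dots$ be the negative eigenvalues of $\LL_q$, and
let $0\le N\le\infty$ be their number. By the Lieb-Thirring inequality \cite{LT},
\begin{equation}\label{LTh}
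\sum_j\kappa_j^{2p-1}\lesssim\|q\|_p^p,\qquad\text{and hence}\qquad
\eta_J:=\sum_{j>J}\kappa_j^7<\infty.
\end{equation}
For each $\lambda\in\mathbb C$ the Lax equations
\begin{equation}\label{Lax}
\LL_u\psi=\lambda\psi,\qquad\partial_t\psi=(2u+4\lambda)\psi'-u'\psi
\end{equation}
are compatible. For fixed $x$ they give a linear system in $t$ for
$(\psi,\psi')$, with coefficients bounded uniformly in $x$. Square integrability
at $\pm\infty$ is therefore preserved, so Weyl solutions remain Weyl solutions
and the eigenvalues do not depend on $t$. We let $\psi_j(x,t)$ be the real
normalized eigenfunctions evolving by \eqref{Lax}. They stay normalized because
$\partial_t\psi^2=(2(\psi^2)''-6u\psi^2+12\lambda\psi^2)'$.

The mass and energy densities $\rho=u^2$ and $e=u'^2+2u^3$ satisfy
$\partial_t\rho=F_1'$ and $\partial_te=F_2'$, where
\begin{equation}\label{flux}
F_1=3e-2u^3-(u^2)'',\qquad F_2=3(u''-2u^2)^2-3u^4+(2u^3-u'^2)''.
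\end{equation}
Thus there are functions $\Phi_1,\Phi_2$ of $(x,t)$ with
\[
\mathrm d\Phi_1=\rho\dd x+F_1\dd t,\qquad\mathrm d\Phi_2=e\dd x+F_2\dd t.
\]

\subsection{Trace formulas and growth in time}
Give $f^{(j)}$ the weight $j+2$. The $n$-th KdV integral
$H_n(f)=\int((f^{(n)})^2+\cdots)\dd x$ has a polynomial density of weight $2n+4$
and a polynomial flux of weight $2n+6$.

\begin{lemma}\label{trace}
If $n$ is even and $f\in C_c^\infty$ is real, then
$\|f^{(j)}\|_\infty\le C_nH_n(f)^{(j+2)/(2n+3)}$ for $0\le j\le n-2$.
\end{lemma}

\begin{proof}
By the Zakharov-Faddeev formula \cite{ZF}, for even $n$
\[
H_n(f)=a_n\sum\varkappa^{2n+3}
+b_n\int_0^\infty k^{2n+2}\log\frac1{1-|\mathcal R(k)|^2}\dd k,\qquad a_n,b_n>0.
\]
Here $-\varkappa^2$ runs over the eigenvalues of $\LL_f$ and $\mathcal R$ is the
reflection coefficient. By scaling we may assume $H_n(f)=1$. Then $\LL_f\ge-C_n$
and $\int k^{2n+2}|\mathcal R|^2\dd k\le C_n$.

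Let $g(\lambda,x)$ be the diagonal Green's function and
$\xi=\pi^{-1}\arg g(\lambda+\mathrm i0,x)\in[0,1]$. Below the spectrum $\xi=0$.
For $\lambda=k^2>0$ we have $g=\mathrm i(|\psi|^2+\mathcal R\psi^2)/2k$, where
$\psi$ is the Jost solution, and so $|\xi-1/2|\le|\mathcal R(k)|$. We use the
representation \cite{GHSZ}
\[
\log\big(2\kappa g(-\kappa^2,x)\big)
=\int\frac{\xi(\lambda,x)-\frac12\mathbf 1_{\lambda>0}}{\lambda+\kappa^2}\dd\lambda
\]
and expand both sides as $\kappa\to\infty$. On the left, the coefficient of
$\kappa^{-2m-2}$ is a nonzero multiple of $f^{(2m)}(x)$ plus a polynomial in
$f,\dots,f^{(2m-2)}$. On the right, it is bounded by
$C_n+C_n\int k^{2m+1}|\mathcal R|\dd k$. For $2m\le n-2$ this is at most a
constant, by the Cauchy-Schwarz inequality and $|\mathcal R|\le1$. Induction on
$m$, with interpolation for the odd derivatives, completes the proof.
\end{proof}

\begin{lemma}\label{growth}
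For every $j$, $\|\partial_x^ju(\cdot,t)\|_\infty\lessapprox1$ on $[0,T]$.
\end{lemma}

\begin{proof}
Call $s>0$ admissible if, with $\Xi=T^s$, we have
$|\partial_x^ju|\le C_j\Xi^{j+2}$ on $\mathbb R\times[0,T]$ for all $j$ and
$T\ge1$. By \eqref{poly}, $s=2$ is admissible. It suffices to show that $0.9s$ is
admissible whenever $s$ is.

Take $n$ large and even, and let $\Lambda=T\Xi^{2n+6}$. Since $q\in L^4$, the
mass of $u(\cdot,t)$ on an interval of length comparable to $\Lambda$ is
$O(\Lambda^{1/2}+T\Xi^6)=O(\Lambda^{1/2})$. The mean of $|u|$ over such an
interval is thus $O(\Lambda^{-1/4})$. Integrating by parts against a cutoff, we
see that the mean of $(u^{(j)})^2$ is $O(\Xi^{2j+2}\Lambda^{-1/4})$. Hence the
modulus of any nonconstant monomial of weight at most $2n+6$ has mean
$O(\Xi^{2n+6}\Lambda^{-1/8})$. At $t=0$ this mean is $O(\Lambda^{-1/8})$.

Fix $(x_0,t)$ and take $a,b$ with $x_0-a,\,b-x_0\in[\Lambda,2\Lambda]$. Let $f$
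be $u(\cdot,t)$ multiplied by a standard cutoff equal to $1$ on $[a,b]$ and
supported in $[a-1,b+1]$. By the local conservation law, $H_n(f)$ is the sum of
the integral of the initial density over $[a,b]$, the time integrals of the flux
at $a$ and $b$, and two integrals over unit intervals. Averaging in $a$ and $b$,
we find a choice for which
\[
H_n(f)\lesssim\Lambda^{7/8}+T\Xi^{2n+6}\Lambda^{-1/8}=2\Lambda^{7/8}.
\]
For $n$ large enough, Lemma \ref{trace} gives
$|\partial_x^ju(x_0,t)|\lesssim T^{0.9s(j+2)}$.
\end{proof}

\subsection{Local mass}
Let $\chi(s)=\pi^{-1}\sech s$ and
\[
\av f=\av f_{x,R}=\int f(x+Rs)\chi(s)\dd s.
\]
We also write $\av{sf}=\int sf(x+Rs)\chi(s)\dd s$, and similarly for other
functions of $s$. The weight in these averages changes by a bounded factor over
distances $O(R)$, and $|\av{f^{(k)}}|\lesssim R^{-k}\av{|f|}$.

For $R\ge1$, integration by parts shows that $a_j=\sum_{i\le j}\av{(u^{(i)})^2}$
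satisfies $a_j^2\lesssim a_{j-1}a_{j+1}$. Hence
$a_j\lesssim a_0^{1-j/n}a_n^{j/n}$ for every $n>j$, and Lemma \ref{growth} gives
\begin{equation}\label{interp}
\av{(u^{(j)})^2}\lessapprox\av{u^2}+T^{-100},\qquad0\le t\le T.
\end{equation}
It follows that $|\partial_t\av{u^2}|\lessapprox R^{-1}(\av{u^2}+T^{-100})$. By
Gronwall's inequality, for each $\eps>0$,
\begin{equation}\label{speed}
\av{u(\cdot,t)^2}_{x,R}\le C_\eps\big(\av{q^2}_{x,R}+T^{-100}\big),
\qquad R=T^{1+\eps},\quad0\le t\le T.
\end{equation}
For $i\in\mathbb Z$ put
\[
m_i=T^{-10}+\sup_{0\le t\le T}\sum_{j\le3}\int_{|x-iT|\le3T}(\partial_x^ju)^2\dd x.
\]
We have $R\av{q^2}\le R^{1-2/p}(R\av{|q|^p})^{2/p}$ and
$\sum_iR\av{|q|^p}_{iT,R}\lesssim R/T$. Since $4/p>1$, \eqref{interp} and
\eqref{speed} yield
\begin{equation}\label{mass}
m_i\lessapprox T^{1/2-\nu},\qquad
\sum_{i\in\mathcal I}m_i^2\lessapprox T^{1-2\nu}\quad\text{if }\#\mathcal I\le2T.
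\end{equation}
The oscillations of $\Phi_1$ and $\Phi_2$ over the rectangle $|x-iT|\le3T$,
$0\le t\le T$ are $\lessapprox m_i$. This is clear along horizontal segments, and
by averaging it holds along at least one vertical segment.

\subsection{Localizing the negative spectrum}
In this subsection $t$ is fixed. The construction is in the spirit of Damanik and
Remling \cite{DR}. If $N>0$, let $r(x)$ be the unique $r>0$ for which the lowest
Dirichlet eigenvalue of $\LL_u$ on $I_x=(x-r,x+r)$ equals $-r^{-2}$. By domain
monotonicity, $r\ge1/\kappa_1$ and $|r(x)-r(y)|\le|x-y|$. If $N=0$ we set
$r=\infty$ and $V=0$.

\begin{lemma}\label{V}
There is a smooth function $V$, comparable to $r^{-2}$, with the following
properties.
\begin{enumerate}
\item $|V'|\lesssim V^{3/2}$, $|V''|\lesssim V^2$, and $u+V=v'+v^2$ for some
smooth bounded real $v$.
\item If $N>0$, every measurable set $A$ contains points $y_i$ such that the
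intervals $I_{y_i}$ are disjoint and $\int_AV^a\lesssim\sum r(y_i)^{1-2a}$ for
$2\le a\le4$. In particular $\int V^a\lesssim\sum\kappa_j^{2a-1}$.
\item $\av{V^2}\lesssim\av{u^2}+R^{-4}$.
\end{enumerate}
All the constants are absolute.
\end{lemma}

\begin{proof}
Since $r$ is Lipschitz, there is a partition $\sum\vartheta_i^2=1$ of bounded
overlap, with $\vartheta_i$ supported in the middle half of some $I_{c_i}$ and
$|\vartheta_i^{(k)}|\lesssim r(c_i)^{-k}$. The IMS localization formula gives
$\LL_u+V\ge0$ for $V=C\sum r(c_i)^{-2}\vartheta_i^2$. So $(\LL_u+V)\phi=0$ has a
positive solution, and we take $v=\phi'/\phi$. It is bounded, being a global
solution of a Riccati equation with a bounded coefficient.

For (2), choose $y_1\in A$ with $r(y_1)\le2\inf_Ar$, delete from $A$ all $x$ for
which $I_x$ meets $I_{y_1}$, and repeat. By the min-max principle, the $j$-th
smallest of the radii $r(y_i)$ is at least $1/\kappa_j$. Hence every point of $A$
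is eventually deleted. A point deleted at step $i$ satisfies $r(x)\ge r(y_i)/2$
and $r(x)\ge|x-y_i|/3$. Integrating $r^{-2a}$ over these points gives (2).

For (3), apply this selection to $A=\{r\le R\}$. The points deleted at step $i$
lie within $3R$ of $y_i$, and $r(y_i)^{-3}\lesssim\int_{I_{y_i}}u^2$ by the
Lieb-Thirring inequality. Outside $A$ we have $V^2\lesssim R^{-4}$.
\end{proof}

When we integrate in $t$, we tacitly replace $V$ by the comparable function
$r^{-2}$, which is continuous in $(x,t)$.

\section{A monotonicity formula}\label{mono}

We keep $t$ fixed. For $\beta\in\mathbb R$, the flux of $e-\beta\rho$ through a
line of velocity $-3\beta$ is
\[
K_\beta=F_2-\beta F_1-3\beta(e-\beta\rho).
\]
Put $E=E_\beta=-u''+2u^2-\beta u$ and $G_\beta[u]=3E^2-3u^4+2\beta u^3$. From
\eqref{flux},
\begin{equation}\label{K}
e-\beta\rho=uE+\tfrac12(u^2)'',\qquad
K_\beta=G_\beta[u]+(2u^3-u'^2-2\beta u^2)''.
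\end{equation}

\begin{lemma}[monotonicity]\label{monolem}
Let $\CC=\av{E_\beta^2+u^4}$ and $\beta_-=\max(-\beta,0)$. There are absolute
constants $c,C>0$ such that, for all $x$, $R$ and $\beta$,
\begin{align}
\av{K_\beta}&\ge c\,\CC-C\big(\av{V^4}+\beta_-^2\av{u^2}+\beta^2R^{-4}+R^{-8}\big),\label{mon}\\
\av e&\ge-C\big(\av{V^3}+R^{-6}\big).\label{energy}
\end{align}
\end{lemma}

\begin{proof}
Call a term negligible if for every $\eps>0$ it is bounded by
$\eps\CC+C_\eps(\av{V^4}+\beta^2R^{-4}+R^{-8})$. The first identity in \eqref{K}
gives $\av{u'^2}\lesssim\CC^{3/4}+(|\beta|+R^{-2})\CC^{1/2}$. By Young's
inequality, $R^{-2}\av{u'^2+|u|^3+|\beta|u^2}$ is negligible. So it is enough to
prove \eqref{mon} with $G_\beta[u]$ in place of $K_\beta$. Since
$|G_\beta-G_0|\le\eps(E_0^2+u^4)+C_\eps\beta^2u^2$, the case $\beta<0$ follows
from the case $\beta=0$. From now on $\beta\ge0$.

\emph{Step 1: a sum of squares.} Let $w=u+V=v'+v^2$. In this step only, write
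\begin{gather*}
X=v'^2,\quad Y=\beta v^2,\quad Z=vv'',\quad U=v^4,\quad P=v^2v',\\
B=-v'''-\beta v',\quad W=Y-\tfrac53U,\quad\widetilde Z=Z+\tfrac23W.
\end{gather*}
Then $P^2=UX$ and
\begin{multline*}
G_\beta[w]=3(B+4P-2Z+2U-Y)^2-3(X+2P+U)^2\\+2\beta v'^3+6XY+6PY+2YU.
\end{multline*}
Define
\begin{multline*}
\Sigma_1=3\big(B+5P+\tfrac16(W-3X)\big)^2
+\big(6\widetilde Z^2+\tfrac{14}3P\widetilde Z+\tfrac{25}3P^2\big)\\
+\tfrac14(W+X)^2+\tfrac23U^2.
\end{multline*}
Expanding both expressions shows that $G_\beta[w]-\Sigma_1$ is the linear
combination of the following terms with the indicated coefficients. Each term is
a derivative.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l}
\text{coefficient}&\text{term}&\text{primitive}\\\hline
-4&X^2+3ZX&vv'^3\\
-2&3XY+YZ&\beta v^3v'\\
-32/3&5P^2+UZ&v^5v'\\
6&(Z+Y)(2X+Z)-BP&v^2v'v''+\beta v^3v'\\
3&B(X-4Z-3Y)&(2Z-X+3Y)v''-\beta vv'^2+\beta^2v^3\\
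2&BY+\beta v'^3&\beta vv'^2-\beta v^2v''-\beta^2v^3/3\\
41/3&BU-4PZ&-v^4v''-\beta v^5/5\\
1&3PX+2PZ&v^3v'^2\\
-235/9&PY&\beta v^5/5\\
1337/27&PU&v^7/7
\end{array}
\]
Thus
\begin{equation}\label{sos}
G_\beta[w]=\Sigma_1+S_1',
\end{equation}
where $S_1$ is the same combination of the primitives.

The form in $(\widetilde Z,P)$ is positive definite. Also $X,Y\ge0$ and
$X+Y=(W+X)+\frac53U$. Therefore
\[
\Sigma_1\gtrsim B^2+P^2+X^2+Y^2+Z^2+U^2\gtrsim(-w''+2w^2-\beta w)^2+w^4.
\]
Using $v''=w'-2vv'$, we read off from the table that
\begin{equation}\label{S1}
|S_1|\lesssim|w'|\Sigma_1^{1/2}+\beta^{1/2}\Sigma_1^{3/4}+\Sigma_1^{7/8}.
\end{equation}
Replacing $w$ by $u=w-V$ changes $-w''+2w^2-\beta w$ by $V''-4Vw+2V^2+\beta V$.
So \eqref{sos} and Young's inequality give the pointwise bound
\begin{equation}\label{first}
G_\beta[u]\ge c(\Sigma_1+E^2+u^4)-C(\beta^2V^2+V^4)+S_1'.
\end{equation}

\emph{Step 2: small amplitudes.} The error $\beta^2V^2$ is too large for
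\eqref{mon}. Where $u$ is small compared with $\beta$, we use another identity.
Let $\beta=1$ and $E_*=E-u^2/3$. A direct computation gives
$G_1[u]=\Sigma_2+S_2'$, where
\begin{gather*}
\Sigma_2=3E_*^2-(4+6u)E_*u'^2+2u'^4+(\tfrac23+10u)u^2u'^2+\tfrac23u^4,\\
S_2=-2u^2u'-\tfrac43u'^3-2uu'^3.
\end{gather*}
If $|u|\le1/15$, then $(4+6u)^2\le20<24$ and $\frac23+10u\ge0$. Hence
\begin{equation}\label{second}
\Sigma_2\gtrsim E^2+u^4+u'^4,\qquad|S_2|\lesssim\Sigma_2^{3/4}
\qquad\text{where }|u|\le1/15.
\end{equation}

\emph{Step 3: gluing.} Let $\Lambda$ be a large absolute constant. Suppose first
that $\beta R^2>\Lambda^2$. By scaling we may assume $\beta=1$ and $R>\Lambda$.
Let $A=\{|u|\ge1/15\}$ and let $A_\Lambda$ be its $\Lambda$-neighborhood. By the
Sobolev inequality, $\int_{y-1}^{y+1}(E^2+u^4)\gtrsim1$ for $y\in A$. Also
$\int_Iu'^2\lesssim\int_I(E^2+u^4+1)$ whenever $1\le|I|\le2$. It follows that
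\begin{equation}\label{nbhd}
\av{(1+u'^2)\mathbf 1_{A_\Lambda}}\lesssim\Lambda\CC.
\end{equation}

Let $\theta=\theta_0(\dist(\cdot,A)/\Lambda)$. Here $\theta_0$ decreases from $1$
to $0$ on $[0,1]$, vanishes afterwards, and satisfies
$|\theta_0'|\lesssim\min(\theta_0,1-\theta_0)^{7/8}$. Multiply \eqref{first} by
$\theta$ and the identity of Step 2 by $1-\theta$, add, and average. Integrate
the terms with $S_1'$ and $S_2'$ by parts. With
$a=R^{-1}+\Lambda^{-1}\mathbf 1_{A_\Lambda}$, \eqref{S1} and \eqref{second} bound
them by
\[
\eps\av{\theta\Sigma_1+(1-\theta)\Sigma_2}+C_\eps\av{a^2w'^2+\beta^2a^4+a^8}.
\]
We obtain, with constants independent of $\Lambda$,
\begin{equation}\label{glued}
\av{G_\beta[u]}\ge c\,\CC-C\av{\theta\beta^2V^2+V^4+a^2(u'^2+V^3)+\beta^2a^4+a^8}.
\end{equation}
The terms coming from the part $R^{-1}$ of $a$ are negligible. By \eqref{nbhd},
those coming from $\Lambda^{-1}\mathbf 1_{A_\Lambda}$ are
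$O(\Lambda^{-1}\CC+\av{V^4})$. We fix $\Lambda$ so large that the first summand
is absorbed. Finally,
$\av{\theta V^2}\le\eps\av{\mathbf 1_{A_\Lambda}}+C_\eps\av{V^4}$ is negligible,
again by \eqref{nbhd}.

If $\beta R^2\le\Lambda^2$, then \eqref{glued} holds with $\theta=1$ and
$a=R^{-1}$. In this case $\beta^2V^2\lesssim V^4+R^{-8}$. This proves
\eqref{mon}.

\emph{Step 4: the energy.} We have
\begin{gather*}
w'^2+2w^3=v''^2+10v^2v'^2+2v^6+(2vv'^2+\tfrac65v^5)',\\
|v'|^3=(vv'|v'|)'-2v|v'|v''.
\end{gather*}
Averaging and using Young's inequality, we get
$\av{w'^2+2w^3}\ge c\av{w'^2+|w|^3}-CR^{-6}$. Since $e$ differs from $w'^2+2w^3$
by at most $\eps(w'^2+|w|^3)+C_\eps V^3$, \eqref{energy} follows.
\end{proof}

\section{Resolution into solitons}\label{resol}

Let $Q_j(x)=-2\kappa_j^2\sech^2\kappa_jx$, and let $x_j(t)$ be the leftmost point
at which $|\psi_j(\cdot,t)|$ attains its maximum. If $N<\infty$, put
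$\kappa_{N+1}=0$.

\begin{theorem}[soliton resolution]\label{main}
Assume Hypothesis \ref{hyp}. Then
\begin{enumerate}
\item $x_j(t)/t\to4\kappa_j^2$ as $t\to\infty$, for every $j$;
\item there is a set $\mathcal T\subset(0,\infty)$ of density one such that, for
every finite $J$ with $0\le J\le N$,
\[
\lim_{\mathcal T\ni t\to\infty}
\Big\|u(\cdot,t)-\sum_{j\le J}Q_j(\cdot-x_j(t))\Big\|_\infty=2\kappa_{J+1}^2;
\]
\item if $N=0$, then for each $a>0$ the set
$\{t\in[0,T]:\|u(\cdot,t)\|_\infty\ge a\}$ has measure $\lessapprox T^{2-4/p}$.
\end{enumerate}
\end{theorem}

The theorem covers all finite sums of the profiles
$A(1+x^2)^{-\alpha/2}\sin(2\omega x+\delta)$ with $\alpha>1/4$ and any
amplitudes. It also covers smooth random potentials with the same decay.

The proof requires three lemmas. The first locates the solitons, the second
controls $u$ far from them, and the third controls $u$ near the small ones. In
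all three, $T$ is large, $\delta\in(0,1)$ is fixed, and
\[
h=T^{-\nu/100},\qquad\ell=T^{1/2}.
\]

\subsection{Soliton tracks}

\begin{lemma}\label{tracks}
There is a family of $O(h^{-14})$ Lipschitz functions $z(t)$ on $[0,T]$, called
tracks, with the following properties. Each track is attached to an eigenvalue
$-\kappa^2\le-h/2$ and satisfies $|\dot z-4\kappa^2|\le\delta\kappa^2$. If
$\kappa_j^2\ge h/2$ and $I$ is an interval with
\begin{equation}\label{hump}
\int_I\psi_j(x,t)^2\dd x\ge h^{10},
\end{equation}
then $\dist(z(t),I)\le\ell$ for some track $z$. For fixed $j$ and large $T$, this
track can be chosen attached to $-\kappa_j^2$, and all tracks attached to
$-\kappa_j^2$ have $z(0)=O(\ell)$. Moreover, part (1) of Theorem \ref{main}
holds.
\end{lemma}

\begin{proof}
By \eqref{LTh} there are $O(h^{-7/2})$ eigenvalues below $-h/4$. Split the
eigenvalues into clusters, that is, maximal groups with consecutive gaps less
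than $2h^6$. Fix a cluster containing an eigenvalue $-\kappa^2\le-h/2$. It is
separated from the rest of the spectrum by a circle $\Gamma$ of radius
$O(h^{5/2})$ at distance at least $h^6$ from the spectrum. On $\Gamma$ we have
$\lambda=-k^2$ with $k=\kappa+O(h^2)$.

For $\lambda\in\Gamma$, let $\psi_\pm$ be the solutions of \eqref{Lax} that are
square integrable at $\pm\infty$, and let $\Psi_\pm=(\psi_\pm,\psi_\pm')$. Cut
$\psi_+$ off on $[x-h,x]$, where $|\Psi_+|\lesssim|\Psi_+(x)|$ by Lemma
\ref{growth}. The resolvent bound then gives
$\|\psi_+\|_{L^2(x,\infty)}\lesssim h^{-8}|\Psi_+(x)|$. Combining this with
\[
(\psi_+'+k\psi_+)(x)=-\int_x^\infty\mathrm e^{-k(y-x)}u\psi_+\dd y
\]
and \eqref{Lax}, we find
\begin{gather*}
|\Psi_+'+k\Psi_+|+|\partial_t\Psi_+-4k^3\Psi_+|\lessapprox\mathcal E\,|\Psi_+|,\\
\mathcal E=h^{-8}\Big(\int\mathrm e^{-\sqrt h|x-y|}u^2\dd y\Big)^{1/2}+|u|+|u'|+|u''|.
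\end{gather*}
By \eqref{mass}, the mean of $\mathcal E$ over any $x$-interval of length $\ell$
is $\lessapprox h^{-9}T^{-\nu/2}=h^{41}$. So the modulus of the space-time
gradient of $\log|\Psi_+|+\kappa x-4\kappa^3t$ has mean $O(h^2)$ over every such
interval. The same argument applies to $\Psi_-$. Thus, for $P=(x,t)$ and
$P^*=(x+\xi,t+\tau)$ in $\mathbb R\times[0,T]$,
\[
\frac{|\Psi_\pm(P^*)|}{|\Psi_\pm(P)|}
\le\exp\big(\mp\kappa(\xi-4\kappa^2\tau)+Ch^2(\ell+|\xi|+|\tau|)\big).
\]

Let $\Pi(P,P^*)=\sum\psi_j(P)\psi_j(P^*)$, with the sum over the cluster. Divide
$\psi_\pm(P^*)\psi_\mp(P)$ by the Wronskian of $\psi_+$ and $\psi_-$. As a
function of $P^*$, the quotient solves \eqref{Lax}, and its Cauchy data at $P$
are the one-sided Cauchy data of the Green's function on the diagonal. These data
are bounded on $\Gamma$ by a power of $T$. For either sign the quotient is
meromorphic in $\lambda$, with residues $-\psi_j(P)\psi_j(P^*)$. Integrating over
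$\Gamma$ with the favorable sign, we get
\[
|\Pi(P,P^*)|\le T^C\mathrm e^{-\kappa|\xi-4\kappa^2\tau|/2}
\qquad\text{if }|\xi-4\kappa^2\tau|\ge\delta\kappa^2|\tau|+\ell.
\]

Put $M(x,t)=\sum\int_{-\infty}^x\psi_j(y,t)^2\dd y$, again summed over the
cluster. By orthonormality,
\[
M(x^*,t^*)-M(x,t)\le\int_{y>x}\int_{y^*<x^*}\Pi\big((y,t),(y^*,t^*)\big)^2\dd y^*\dd y.
\]
With $\mu(\tau)=4\kappa^2\tau-\delta\kappa^2|\tau|$, it follows that
\begin{equation}\label{transport}
M(x+\mu(\tau)-\ell,t+\tau)\le M(x,t)+T^{-10}.
\end{equation}
The function $M(\cdot,t)$ increases strictly from $0$ to the size $n$ of the
cluster. Define $y_s(t)$ by $M(y_s(t),t)=s$, and let
\[
z_s(t)=\sup_{0\le t^*\le T}\big(y_s(t^*)+\mu(t-t^*)\big).
\]
Then $|\dot z_s-4\kappa^2|\le\delta\kappa^2$, and \eqref{transport} gives
$y_s\le z_s\le y_{s+T^{-10}}+\ell$. The tracks of the cluster are the $z_s$ with
$s$ a multiple of $h^{10}/4$ in $[h^{10}/4,\,n-h^{10}/4]$. We attach them to
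$-\kappa^2$. An interval satisfying \eqref{hump} for some $j$ in the cluster
contains both $y_s(t)$ and $y_{s+T^{-10}}(t)$ for one such $s$. It is therefore
within $\ell$ of $z_s(t)$.

For fixed $j$ and large $T$, the cluster of $-\kappa_j^2$ is a single point, and
$z_s(0)=O(\ell)$ because $\psi_j(\cdot,0)$ decays exponentially. By
\eqref{transport} with $\tau=\pm T$, the integral of $\psi_j(\cdot,T)^2$ over
$|x-4\kappa_j^2T|\ge\delta\kappa_j^2T+2\ell$ is $O(T^{-10})$. Since
$\|\psi_j'\|_2\lessapprox1$, we have $|\psi_j|\lesssim T^{-2}$ on that set, while
$\max|\psi_j|\gtrsim T^{-1/2}$. As $\delta$ is arbitrary,
$x_j(T)/T\to4\kappa_j^2$.
\end{proof}

If $r(x,t)\le h^{-1/2}$, then the normalized Dirichlet ground state $\phi$ on
$I_x$ satisfies
\[
-h\ge\int(\phi'^2+u\phi^2)\ge-\frac h2-\kappa_1^2\sum_{\kappa_j^2\ge h/2}\int_{I_x}\psi_j^2.
\]
So $I_x$ satisfies \eqref{hump} for some $j$, and we conclude that
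\begin{equation}\label{near}
r(x,t)\le h^{-1/2}\ \Longrightarrow\ |x-z(t)|\le2\ell\ \text{ for some track }z.
\end{equation}

\subsection{Far from the tracks}
Let $A_0=3+5\kappa_1^2$.

\begin{lemma}\label{far}
Fix $a>0$. Consider the times $t\in[0,T]$ for which $|u(x,t)|\ge a$ at some $x$
with $|x-z(t)|\ge A_0\ell$ for all tracks $z$. The set of these times has measure
$\lessapprox T^{1-2\nu}h^{-1}+Th$, which is $o(T)$.
\end{lemma}

\begin{proof}
Take a maximal $1$-separated set of such times, and for each choose a point
$P=(x,t)$ as in the statement. It suffices to bound the number of these points.
Fix $i$ such that the number $n_i$ of points with $|x-iT|\le T/2$ is positive.
Let $d(x,t)$ be the Euclidean distance to those $n_i$ points.

We average at a scale that grows with this distance:
\[
R(x,t)=(h^{-2}+d(x,t))^{1/2},\qquad
\widetilde\Phi_k(x,t)=\av{\Phi_k(\cdot,t)}_{x,R(x,t)},\qquad k=1,2.
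\]
We work in the rectangle $|x-iT|\le2T$, $0\le t\le T$, where
$h^{-1}\le R\lesssim T^{1/2}$ and $|\nabla R|\le R^{-1}$. For $s=(y-x)/R(x,t)$ we
have $R(y,t)\le(1+|s|)R(x,t)$ and $R(x,t)^2\le R(y,t)^2+|x-y|$. Therefore
\begin{equation}\label{kernel}
\frac{(1+|s|)\chi(s)}{R(x,t)}\lesssim\frac{\mathrm e^{-|s|/2}}{R(y,t)},\qquad
\int\frac{(1+|s|)\chi(s)}{R(x,t)}\dd x\lesssim1.
\end{equation}

\emph{Step 1: the Jacobian.} We claim that
$D=\partial_x\widetilde\Phi_1\,\partial_t\widetilde\Phi_2
-\partial_t\widetilde\Phi_1\,\partial_x\widetilde\Phi_2$ satisfies, almost
everywhere and for each $\eps>0$,
\begin{equation}\label{Jac}
D\ge c\av{u^2}\av{u^4}-C\av{V^4}^{3/2}-C_\eps T^\eps R^{-6}.
\end{equation}
We have
\[
\partial_x\widetilde\Phi_1=\av\rho+R_x\av{s\rho},\qquad
\partial_t\widetilde\Phi_1=\av{F_1}+R_t\av{s\rho},
\]
and likewise for $\widetilde\Phi_2$ with $e$ and $F_2$. If $\av\rho<T^{-100}$,
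all four derivatives are $\lessapprox T^{-50}$ by \eqref{interp} and the
Cauchy-Schwarz inequality, and \eqref{Jac} is clear.

Otherwise put $\beta=\av e/\av\rho$ and $f=e-\beta\rho$, so that $\av f=0$. Then
\[
D=\big(\av\rho+R_x\av{s\rho}\big)\av{K_\beta}
+\av{sf}\big(R_t\av\rho-R_x\av{F_1}\big).
\]
By \eqref{interp}, $|\beta|\lessapprox1$ and $|\av{F_1}|\lessapprox\av\rho$.
Splitting the integral at $|s|=\log^2T$ gives $\av{|s|\rho}\lessapprox\av\rho$.
Hence the factor in front of $\av{K_\beta}$ lies between $\av\rho/2$ and
$2\av\rho$. By \eqref{K}, $|\av{sf}|\lesssim\CC^{3/4}+R^{-2}\CC^{1/2}$, and the
factor multiplying $\av{sf}$ is $\lessapprox\av\rho/R$ in modulus. Now
\eqref{mon} and Young's inequality give
\[
D\ge\av\rho\big(c\,\CC-C\av{V^4}-C_\eps T^\eps R^{-4}\big)-C(\beta_-\av\rho)^2.
\]
By \eqref{energy}, $(\beta_-\av\rho)^2\lesssim\av{V^4}^{3/2}+R^{-12}$. Since
$\av\rho^3\le\av\rho\CC$, one more use of Young's inequality proves \eqref{Jac}.

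\emph{Step 2: integration.} Let $0\le\zeta(x)\le1$ equal $1$ for $|x-iT|\le T$
and $0$ for $|x-iT|\ge2T$, with $|\zeta'|\lesssim1/T$. Normalize $\Phi_1$ by
$\Phi_1(iT,0)=0$, so that $|\widetilde\Phi_1|\lessapprox m_i$ in the rectangle.
The functions $\widetilde\Phi_k$ are Lipschitz there, and Stokes' formula gives
\[
\iint\zeta D=-\iint\zeta'\,\widetilde\Phi_1\partial_t\widetilde\Phi_2
-\Big[\int\zeta\,\widetilde\Phi_1\partial_x\widetilde\Phi_2\dd x\Big]_{t=0}^{t=T}.
\]
By \eqref{kernel}, $\int_{|x-iT|\le2T}|\nabla\widetilde\Phi_2|\dd x\lessapprox m_i$
for almost every $t$, and the same bound for $\partial_x\widetilde\Phi_2$ holds
for every $t$. Hence $\iint\zeta D\lessapprox m_i^2$.

We next integrate the three terms on the right of \eqref{Jac}. By Lemma
\ref{growth} and \eqref{KdV}, $|u|\ge a/2$ within distance $T^{-\eps}$ of each
point $P$. Consider the $(x,t)$ within $h^{-1}$ of $P$ in space and within
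$T^{-\eps}/2$ in time. There $R$ is comparable to $h^{-1}$ and
$\av{u^2}\av{u^4}\gtrsim a^6T^{-2\eps}h^2$. These sets are disjoint, so
\[
n_ih\lessapprox\iint\zeta\av{u^2}\av{u^4}.
\]
Next,
\[
\iint R^{-6}\le n_i\int_{\mathbb R^2}(h^{-2}+|P|)^{-3}\dd P\lesssim n_ih^2.
\]
Finally, if $r(y,t)\le h^{-1/2}$, then \eqref{near} and the choice of $A_0$ give
$d(y,t)\ge\ell$, so that $R(y,t)\ge T^{1/4}$. At all other points $V\lesssim h$.
Since $\int V^4\lesssim1$, \eqref{kernel} shows that
$\av{V^4}\lesssim h^4+T^{-1/4}\lesssim h^4$. Thus
$\av{V^4}^{3/2}\lesssim h^2\av{V^4}$. Using \eqref{kernel} once more, we arrive
at
\[
n_ih\lessapprox m_i^2+h^2\int_0^T\!\!\int_{|y-iT|\le3T}V^4\dd y\dd t+n_ih^2.
\]
The last term is absorbed by the left side. Summing in $i$ and using
\eqref{mass} completes the proof.
\end{proof}

If $N=0$, then $V=0$ and there are no tracks. The proof then works with
$h=T^{-b}$ for arbitrarily small $b>0$, and the term $Th$ is absent. This proves
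part (3) of Theorem \ref{main}.

\subsection{Near the small solitons}

\begin{lemma}\label{rad}
Let $0\le J\le N$ be finite, $\sigma>0$ and $0<a\le1$. Consider the times $t$ for
which $|u(x,t)|\ge a$ at some $x$ with $|x-4\kappa_j^2t|\ge\sigma t$ for all
$j\le J$. The set of these times has upper density at most $Ca^{-4}\eta_J$, where
$C$ depends only on $q$.
\end{lemma}

\begin{proof}
Call a track fast if it is attached to one of the first $J$ eigenvalues, and slow
otherwise. If $J\ge1$, take $\delta$ so small that $\delta\kappa_1^2<\sigma/2$
and $(4+\delta)\kappa_{J+1}^2<(4-\delta)\kappa_J^2$. For $t\ge T^{3/4}$, the
points $x$ in the statement are farther than $A_0\ell$ from the fast tracks. By
Lemma \ref{far}, we need only consider points within $A_0\ell$ of a slow track.

Divide the slow tracks into $O(\log T)$ classes according to the dyadic interval
$[\omega,2\omega)$ containing $\kappa^2$. In each class, reorder the tracks
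pointwise so that $z_1\le z_2\le\cdots$. Replace them by $\tilde z_1=z_1$ and
$\tilde z_m=\max(z_m,\tilde z_{m-1}+\ell)$. The new tracks of a class are
$\ell$-separated, and at each time every old track is within $\ell$ of a new one.
The bounds $3\omega\le\dot z\le10\omega$ and $\dot z\le(4+\delta)\kappa_{J+1}^2$
are preserved. From now on the slow tracks are the new ones.

Fix a slow track $z$ of class $\omega$. Let $\gamma=\eps_0\omega$, where $\eps_0$
is a small absolute constant. With averages centered at $z(t)$ and $R=\ell$,
\eqref{flux} gives
\[
\frac{\mathrm d}{\mathrm dt}\av{\Phi_2+\gamma\Phi_1}
=\av{K_0}+(\dot z+3\gamma)\av e+\gamma\av{\dot zu^2-2u^3-(u^2)''}.
\]
Since $\ell^{-2}=o(\omega)$, the last term is at least
$\gamma\omega\av{u^2}-\eps_0\av{u^4}$. By \eqref{energy} and Lemma \ref{V}(3),
the middle term is at least
\[
-C\omega(\av{V^3}+\ell^{-6})\ge-\gamma\omega\av{u^2}-C\av{V^4}-C\ell^{-4}.
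\]
We apply \eqref{mon} to the first term and integrate in time. By \eqref{mass},
the oscillation of $\av{\Phi_2+\gamma\Phi_1}$ along the track is
$\lessapprox T^{1/2-\nu}$. Multiply by $\ell$ and sum over the slow tracks. With
$\Omega(x,t)=\sum_z\chi((x-z(t))/\ell)$, the result is
\begin{equation}\label{smooth}
\int_0^T\!\!\int\Omega\,(E_0^2+u^4)\dd x\dd t
\lesssim\int_0^T\!\!\int\Omega V^4\dd x\dd t+o(T),
\end{equation}
because $h^{-14}\ell\,T^{1/2-\nu}=T^{1-0.86\nu}$. Suppose $|u(x,t)|\ge a$ at a
point within $(A_0+1)\ell$ of a slow track. Then the inner integral on the left
is $\gtrsim a^4$ by the Sobolev inequality. It remains to show that the right
side of \eqref{smooth} is at most $CT\eta_J+o(T)$.

Call $t$ exceptional if a slow track is within $2\ell/h$ of a fast track, or of a
slow track whose class is neither the same nor adjacent. The relative speed of
such a pair is $\gtrsim h$. So the exceptional times have measure
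$O(h^{-30}\ell)$. Since $\Omega\lesssim\log T$, they contribute $o(T)$.

Let $t$ be any other time. Then $\Omega\lesssim1$, and $\Omega=o(1)$ at distance
more than $\ell/h$ from the slow tracks. On $\{r>h^{-1/2}\}$ the integral of
$V^4$ is $\lesssim h^{4-p}\int V^p=o(1)$. Apply Lemma \ref{V}(2) to the remaining
set. We obtain $O(h^{-7/2})$ disjoint intervals with radii
$r_1\le r_2\le\dots\le h^{-1/2}$, all farther than $\ell$ from the fast tracks.
None of them satisfies \eqref{hump} with $j\le J$. Consider the operator
\[
\LL_u+\sum_{j\le J}\kappa_j^2(\,\cdot\,,\psi_j)\psi_j,
\]
whose negative eigenvalues are $-\kappa_j^2$, $j>J$. On unit vectors in the span
of the Dirichlet ground states of the first $m$ intervals, its form is at most
$-r_m^{-2}+O(h^6)\le-r_m^{-2}/2$. By the min-max principle,
$r_m^{-2}\le2\kappa_{J+m}^2$. So the remaining set contributes
$\lesssim\sum r_m^{-7}\lesssim\eta_J$.
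\end{proof}

\subsection{Extracting the solitons}

\begin{proof}[Proof of Theorem \ref{main}]
Only part (2) remains. Let $f_J(t)$ be the norm appearing there. We first show
that, for $0<a\le1$,
\begin{equation}\label{goal}
\text{the upper density of }\{t:f_J(t)\ge2a\}\text{ is at most }Ca^{-4}\eta_J.
\end{equation}
For $J=0$ this follows from Lemma \ref{rad}. Let $J\ge1$ and choose
$4\kappa_{J+1}^2<c_0<c_1<4\kappa_J^2$. On $x\le c_1t$ the $J$ solitons tend to
zero uniformly, and Lemma \ref{rad} applies to $u$. It is therefore enough to
prove that, along a set of density one,
\begin{equation}\label{right}
\sup_{x\ge c_1t}\Big|u(x,t)-\sum_{j\le J}Q_j(x-x_j(t))\Big|\to0.
\end{equation}

We remove the first $J$ eigenvalues by Darboux transformations \cite{DT}. Put
$u_1=u$. Given $u_j$, let $v_j$ be the logarithmic derivative of the ground state
of $\LL_{u_j}$, and define $u_{j+1}$ by
\begin{equation}\label{Darboux}
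u_j=v_j'+v_j^2-\kappa_j^2,\qquad u_{j+1}=-v_j'+v_j^2-\kappa_j^2.
\end{equation}
Then $u_{j+1}$ is a KdV solution with values in $C_b^\infty$, and its negative
eigenvalues are $-\kappa_i^2$, $i>j$. Its initial profile satisfies Hypothesis
\ref{hyp}. Indeed, $w=v_j+\kappa_j$ tends to $0$ at $+\infty$ and solves
$w'=(2\kappa_j-w)w+u_j$. So for large $x$,
$|w(x)|\le\int_x^\infty\mathrm e^{-\kappa_j(y-x)}|u_j|\dd y$. The same argument
works at $-\infty$, and hence $u_{j+1}=2(v_j^2-\kappa_j^2)-u_j\in L^p$ at $t=0$.

Apply Lemma \ref{rad} to $u_{J+1}$, taking into account more and more of its
eigenvalues. All its soliton speeds are less than $c_0$. We conclude that
$\sup_{x\ge c_0t}|u_{J+1}|\to0$ along a set $\mathcal T_J$ of density one.

Let $\mathcal T_J\ni t_n\to\infty$ and $y_n\ge c_1t_n$. We pass to subsequences
freely. The translates $u_{J+1}(y_n+\cdot,t_n)$ tend to zero locally uniformly. A
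solution of $v'=v^2-f$ on $[x-1,x+1]$ obeys
$|v(x)|\lesssim1+\sup_{[x-1,x+1]}|f|^{1/2}$. Going backwards through
\eqref{Darboux}, we may thus assume that the translates of all $v_j$ converge in
$C^1_{\rm loc}$ and that $u(y_n+\cdot,t_n)\to U$ locally uniformly. The potential
$U$ is obtained from $0$ by nonsingular Darboux transformations at
$-\kappa_J^2,\dots,-\kappa_1^2$. Hence it is zero or a multisoliton profile whose
eigenvalues are among these numbers \cite{DT}. We make two observations.

(a) If $-\kappa_j^2$ is an eigenvalue of $\LL_U$, then cutoffs of its
eigenfunction are approximate eigenfunctions for the translated operators. Since
$-\kappa_j^2$ is simple and isolated, $\pm\psi_j(y_n+\cdot,t_n)$ converges to
that eigenfunction in $L^2$.

(b) If $y_n=x_j(t_n)$, then $\psi_j(y_n+\cdot,t_n)/\psi_j(y_n,t_n)$ converges to
a bounded solution of $\LL_U\psi=-\kappa_j^2\psi$ whose modulus attains its
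maximum $1$ at $0$. So $-\kappa_j^2$ is an eigenvalue of $\LL_U$.

Return to a general sequence $y_n$, and assume that each $x_j(t_n)-y_n$ has a
finite or infinite limit. If the limit is finite, then $-\kappa_j^2$ is an
eigenvalue of $\LL_U$ by (b). Conversely, if it is an eigenvalue, then (a)
applies at both centers $y_n$ and $x_j(t_n)$, which forces the limit to be
finite. By part (1), this happens for at most one $j$. Thus either $U=0$ and all
the solitons escape, or $U$ is a translate of a single $Q_j$. In the latter case
(b) shows that its center is $\lim(x_j(t_n)-y_n)$. In both cases
$u(y_n,t_n)-\sum_{j\le J}Q_j(y_n-x_j(t_n))\to0$. This proves \eqref{right} and
\eqref{goal}.

For $J'>J$ the solitons separate by part (1), so
$|f_J-2\kappa_{J+1}^2|\le f_{J'}+o(1)$. Use \eqref{goal} with $J'=N$ if
$N<\infty$, and with $J'\to\infty$ otherwise. It shows that
$\{t:|f_J(t)-2\kappa_{J+1}^2|\ge a\}$ has density zero for all $J$ and $a>0$. The
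usual diagonal argument produces a single set $\mathcal T$ that serves for every
$J$.
\end{proof}

\begin{corollary}[positons disperse]\label{pos}
Assume Hypothesis \ref{hyp}. Then $\sup_{x\le0}|u(x,t)|\to0$ as $t\to\infty$ in
$\mathcal T$. If $u(x+\xi,t+\tau)\equiv u(x,t)$ for some $\xi\in\mathbb R$ and
$\tau>0$, then $u$ is zero or a single soliton.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{main} by taking $J=N$ or
$J\to\infty$. In the periodic case, $x_j(t+\tau)=x_j(t)+\xi$. So
$4\kappa_j^2=\xi/\tau$ for all $j$, and $N\le1$. The function $f_N$ is periodic
and tends to zero along $\mathcal T$, so it vanishes almost everywhere.
\end{proof}

The bounded positons of \cite{Ryb} travel along the rays $x=-12\omega_n^2t$. For
smooth data, Corollary \ref{pos} thus answers Pelinovsky's question in the sense
of convergence along a set of density one: positons disperse and are not
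breathers. The conclusion does not depend on the norming constants, and it holds
equally for dense point or singular continuous positive spectrum.

\section{Examples showing sharpness}\label{examples}

We build initial profiles from widely separated wave packets, each prepared so
that it focuses at a prescribed time.

\begin{theorem}[sharpness]\label{sharp}
For each of the following two properties there is a real $q\in C_b^\infty$ with
$\LL_q\ge0$ that has it:
\begin{enumerate}
\item $q\in L^p$ for all $p>4$, and $\liminf_{t\to\infty}\|u(\cdot,t)\|_\infty>0$;
\item $q\in L^p$ for all $p>2$, and $\limsup_{t\to\infty}\|u(\cdot,t)\|_\infty>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $v$ solve $\partial_tv-6v^2v'+v'''=0$ with small nonzero Schwartz data. By
the conservation laws, $v(\cdot,t)$ is bounded in every $H^m$. By
Harrop-Griffiths \cite[Theorem 1.1]{HG}, for $|t|\ge1$,
\[
|v|\lesssim|t|^{-1/3},\qquad|v'|\lesssim|t|^{-2/3}(1+|x|\,|t|^{-1/3})^{1/4}.
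\]
The Miura transform $U=v'+v^2$ solves the KdV equation, and $U\ne0$ since
$\int U=\int v^2$. For $|x|\le T^{1+2\eps}$ these bounds give
$|U(x,-T)|\lesssim T^{-1/2+\eps}$. For larger $|x|$, \eqref{interp} and
\eqref{speed}, applied to the solution $U(-x,-t)$, give $|U(x,-T)|\lesssim T^{-1}$.
Since the mass is conserved,
\begin{equation}\label{packet}
\|U(\cdot,-T)\|_p^p\lessapprox T^{1-p/2},\qquad p\ge2.
\end{equation}
After a translation, there are $a,\tau>0$ with $|U(0,t)|\ge2a$ for $|t|\le\tau$.

Let $\vartheta\in C_c^\infty$ equal $1$ on $[-1,1]$, and put
$v_n(x)=\vartheta(x/L_n)v(x,-n\tau)$ with $L_n\ge1$. For $S\subset\mathbb N$
define
\[
q=w'+w^2,\qquad w=\sum_{n\in S}v_n(\cdot-y_n),
\]
where the $y_n$ make the supports disjoint. Then $\LL_q\ge0$. All such $q$, their
translates, and the functions $U(\cdot,-n\tau)$ lie in one bounded set
$\mathcal B\subset C_b^\infty$, independent of the $L_n$ and $y_n$.

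By locality we can choose each $L_n$ so large that the following holds. Every
solution whose initial profile lies in $\mathcal B$ and equals $U(\cdot,-n\tau)$
on $[-L_n,L_n]$ has modulus at least $a$ at $x=0$ for $|t-n\tau|\le\tau$. We also
require $\|v_n'+v_n^2-U(\cdot,-n\tau)\|_{H^1}\le2^{-n}$. Then
\[
|u(y_n,t)|\ge a\qquad\text{for }n\in S,\ |t-n\tau|\le\tau,
\]
and \eqref{packet} gives $\|q\|_p^p\le C_{p,\eps}\sum_{n\in S}n^{1-p/2+\eps}$.
The choice $S=\mathbb N$ proves (1), and $S=\{2^k:k\ge1\}$ proves (2).
\end{proof}

Neither profile has negative eigenvalues. The first therefore shows that Theorem
\ref{main} fails for every $p>4$. The second shows that $\mathcal T$ cannot be
replaced by $(0,\infty)$ for any $p>2$.

\end{document}
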